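\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\remark}{\noindent{\bf Remark}. }
\newcommand{\remarks}{\noindent{\bf Remarks}. }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bs}{\overline{\sigma}}
\newcommand{\bt}{\overline{\tau}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
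\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vd}{\operatorname{vd}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A Converse to the Bogomolov Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a surface of general type with a smooth connected canonical curve, slope semistable sheaves exist whenever the expected dimension of their moduli space is non-negative. This holds for every rank, determinant and polarization, and extends the known existence theorems for K3 and abelian surfaces. The method is an integration by parts on the moduli space, and it applies to any surface with a holomorphic two-form. In an appendix we bound the space of Higgs fields with values in a theta characteristic.
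\end{abstract}

\section{Introduction}\label{sec:intro}

This paper rests on one observation: on a surface with a holomorphic two-form, a single moduli space of sheaves with very large second Chern class can force the smaller moduli spaces to be non-empty.

The Hitchin-Kobayashi correspondence turns stability into the existence of special metrics, and the metrics constrain the Chern classes. For a bundle of rank $r$ on a surface the constraint is the Bogomolov inequality \cite{Bo},
$$\Delta=2rc_2-(r-1)c_1^2\ \ge\ 0\ .$$
Simpson \cite{S} proved it for Higgs bundles. Bradlow and G\'omez \cite{BG} found its form for extensions of Higgs bundles, and constructed the corresponding moduli spaces. Results of this kind tell us when a moduli space is empty. We are concerned here with the opposite question, namely for which Chern classes the stable objects, and hence the special metrics, do exist. The basic case is that of sheaves, since a stable sheaf is also a stable Higgs sheaf.

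Stable bundles always exist when $c_2$ is large. In rank two there are explicit bounds going back to Taubes \cite{Ta} and Gieseker \cite{Gi}. In arbitrary rank there are bounds which depend on the polarization (see \cite{LQ} and \cite[Chapter 5]{HL}). Exact answers are known on special surfaces, among them the plane \cite{DLP}, Hirzebruch surfaces \cite{CH}, and K3 and abelian surfaces (by work of Mukai, Kuleshov and Yoshioka; see \cite{Y}). These rely on exceptional bundles, or on deformations and Fourier-Mukai transforms, which are not available on a typical surface of general type. For such surfaces the closest result we know is that of Brussee \cite{Br}, who obtained a quantitative existence theorem in rank two, for regular surfaces with $p_g>0$, from Donaldson and Seiberg-Witten invariants.

Our main result (Theorem \ref{thm:main}) concerns a surface $X$ with a smooth connected canonical curve of genus at least two. It says that, for every rank, determinant and polarization, a slope semistable torsion free sheaf exists as soon as
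\begin{equation}\label{eq:intro}
\Delta\ \ge\ (r^2-1)\,\chi(\cO_X)\ .
\end{equation}
This is exactly the condition that the expected dimension of the moduli space be non-negative. The theorem covers, for example, all smooth complete intersections of general type, and it puts no restriction on the irregularity. The same proof works on K3 and abelian surfaces, where for coprime rank and degree (\ref{eq:intro}) is also necessary. There is a version for every surface with $p_g>0$ (Theorem \ref{thm:general}), with a correction term which counts Higgs fields on a canonical divisor. Through the Hitchin-Kobayashi correspondence we get Hermitian-Einstein bundles of any rank and determinant with $\Delta<(r^2-1)\chi(\cO_X)+2r$ (Corollary \ref{cor:HE}).

The proof takes place on one moduli space with $c_2\gg 0$, where the results of Gieseker-Li \cite{GL} and O'Grady \cite{OG2} apply. In Section \ref{sec:loop} we treat the Atiyah class of the universal sheaf as the variable in a matrix integral, and integrate by parts. The resulting equations, together with their complex conjugates, are solved in Section \ref{sec:solve}. They identify a visibly non-zero integral, built from Mukai's two-form, with the integral of a class supported on sheaves that have many singular points. The double dual of such a sheaf has small $c_2$.

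Several of these ideas have a history. The two-form was used by O'Grady \cite{OG1} to prove non-vanishing of Donaldson polynomials in rank two, and lowering $c_2$ by reaching the boundary of the moduli space is central to \cite{OG2}. Our equations are modelled on the anomaly equations of Cachazo, Douglas, Seiberg and Witten \cite{CDSW}, with the two-form playing the part of a mass as in \cite{W}. They are relatives of the Virasoro constraints of \cite{BLM}. Their solution is the one that physicists attach to the confining vacua \cite{DS}, which underlie the predictions of Mari\~no and Moore \cite{MM} for higher rank Donaldson invariants. None of these results or predictions from physics is assumed, and no virtual classes are needed.

Finally, in the Appendix, we show that a general bundle on a smooth curve of genus at least two has, up to scale, at most one traceless Higgs field with values in a given theta characteristic. This is what removes the correction term.

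\section{The Objects}\label{sec:objects}

The following notation is used throughout.
\begin{itemize}
\item $X$ is a smooth connected complex projective surface, with canonical bundle $K$ and an ample divisor $H$.
\item $\sigma$ is a non-zero holomorphic two-form on $X$, scaled so that $\int_X\sigma\bs=1$. Its divisor is $C$. For now $C$ may be empty, singular or non-reduced.
\item $r\ge2$ is an integer and $L$ is a line bundle on $X$.
\item A subscript $0$ on $\End$, $\Hom$ or $\Ext$ denotes the traceless part.
\end{itemize}

\begin{definition}
A sheaf of type $(r,L,c)$ is a torsion free sheaf on $X$ of rank $r$, with determinant $L$ and with $c_2=c$. Its discriminant and expected dimension are
\begin{equation}
\Delta=2rc-(r-1)L^2\ ,\qquad \vd(r,L,c)=\Delta-(r^2-1)\chi(\cO_X)\ .
\end{equation}
\end{definition}

\begin{definition}\label{def:kappa}
We write $\kappa=\kappa(X,\sigma,r,L)$ for the least value of
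$$h^0(C,\End_0V\otimes K|_C)$$
as $V$ runs over the vector bundles on $C$ of rank $r$ and determinant $L|_C$. If $C$ is empty then $\kappa=0$.
\end{definition}

\remark The stack of these bundles $V$ is smooth, because $C$ has dimension one. It is also irreducible: after a sufficiently ample twist, any two of them are extensions of the same line bundle by $\cO_C^{\,r-1}$. Thus the value $\kappa$ is taken on a dense open substack. Notice that $\kappa$ does not depend on $H$.

\section{Stability and the Moduli Space}\label{sec:stability}

\begin{definition}
The slope of a torsion free sheaf $E$ is $\mu(E)=c_1(E)\cdot H/\rk E$. We call $E$ stable (resp.\ semistable) if $\mu(E')<\mu(E)$ (resp.\ $\le$) for all subsheaves with $0<\rk E'<\rk E$.
\end{definition}

\remark These conditions depend only on the vector bundle $E^{\vee\vee}$, and $c_2(E)-c_2(E^{\vee\vee})$ is the length of $E^{\vee\vee}/E$. Replacing $E$ by the kernel of a surjection $E\to\CC_x$ raises $c_2$ by one. To find a (semi)stable sheaf of type $(r,L,c)$ it is therefore enough to find one with $c_2\le c$.
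\medskip

We need the following known facts. We write $\pi$ for the projection from $X\times M$ to $M$.

\begin{thm}\label{thm:moduli}
Suppose that $r$ and $L\cdot H$ are coprime, and let $M$ be the projective moduli scheme of stable sheaves of type $(r,L,c)$. For all sufficiently large $c$ the following hold.
\begin{enumerate}
\item $M$ is non-empty, irreducible, normal and a local complete intersection, of dimension $d=\vd(r,L,c)$. Its general point is a vector bundle $E$ with $H^2(\End_0E)=0$.
\item There is a universal sheaf $\EE$ on $X\times M$, with $\det\EE=L\boxtimes N$ for a line bundle $N$ on $M$.
\item There is a generically injective morphism from $M$ to a projective space, under which the hyperplane class pulls back to a positive multiple of
$-\pi_*\big(H\cdot\ch_2(\EE\otimes N^{-1/r})\big)$.
\end{enumerate}
\end{thm}

Here $\ch(\EE\otimes N^{-1/r})$ means $\ch(\EE)\,e^{-c_1(N)/r}$. Part 1 is in \cite{GL}, \cite{OG2}; see also \cite[\S5.2, \S9.3, \S9.4]{HL}. Part 2 is in \cite[\S4.6]{HL}. The morphism in Part 3 is J.~Li's morphism to the Donaldson-Uhlenbeck compactification \cite[\S8.2]{HL}, and the class is that of its determinant line bundle, computed by Grothendieck-Riemann-Roch.

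At a vector bundle $E$ the tangent space to $M$ is $H^1(\End_0E)$. It carries Mukai's two-form (cf.\ \cite{Mu}, \cite[Chapter 10]{HL})
\begin{equation}\label{eq:mukai}
(v,v')\longmapsto\int_X\sigma\,\tr(v\cup v')\ .
\end{equation}

\begin{lemma}\label{lem:rank}
If $c$ is sufficiently large, then at a general point of $M$ the form (\ref{eq:mukai}) has rank at least $d-\kappa$.
\end{lemma}

\pf Start from any stable sheaf $E$ of rank $r$ and determinant $L$. A non-zero $\varphi\in\Hom(E,E\otimes K^2)_0$ is not scalar at a general point $x$, so it fails to preserve the kernel $E'$ of some surjection $E\to\CC_x$. Hence $\Hom(E',E'\otimes K^2)_0$ is a proper subspace of $\Hom(E,E\otimes K^2)_0$. After finitely many steps this space is zero, and it remains zero under modifications at further points. By Serre duality, for all large $c$ some sheaf in $M$ has $\Ext^2(E,E(-C))_0=0$. This is an open condition and $M$ is irreducible, so it holds for a general bundle $E$ in $M$.

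For such $E$ the restriction map $H^1(X,\End_0E)\to H^1(C,\End_0E|_C)$ is onto. The restrictions of the bundles near $E$ thus fill an open set in the stack of bundles on $C$ with determinant $L|_C$. By the Remark after Definition \ref{def:kappa}, a general $E$ has $h^0(C,\End_0E\otimes K|_C)=\kappa$.

By Serre duality the kernel of (\ref{eq:mukai}) is the kernel of multiplication by $\sigma$ from $H^1(\End_0E)$ to $H^1(\End_0E\otimes K)$. This is a quotient of $H^0(C,\End_0E\otimes K|_C)$.
\qed

\section{Algebraic Description and Loop Equations}\label{sec:loop}

In this section and the next, $M$ is as in Theorem \ref{thm:moduli}. We work in derived categories, with derived tensor products and the Koszul sign rule, and we omit pull-backs from the notation.

\subsection{Functions and Vector Fields}

Since $M$ is a reduced local complete intersection, its cotangent complex is the sheaf $\Omega_M$, which has projective dimension at most one. Since $M$ is normal, the local ring at a singular point has depth at least two, so $\Omega_M$ has positive depth there. Thus $\Omega_M$ is torsion free. Set
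$$G=\Omega_M[1]\ ,\qquad \cS=\bigoplus_{j\ge0}\Sym^jG\ ,\qquad B=H^*(M,\cS)\ .$$
Here $\Sym^jG$ is the symmetric summand of $G^{\otimes j}$. It is a perfect complex in degrees $\le-j$, equal to $\Omega^j_M[j]$ on the smooth locus. The ring $B$ is graded commutative. In the same way we put $\cS_X=\bigoplus\Omega_X^j[j]$, and identify its cohomology with $H^*(X,\CC)$ by the Hodge decomposition. For instance $\bs$ is a class of degree two, lying in $H^2(\cO_X)$.

Let $\cA=R\mathcal{H}om(\EE,\EE)$. The trace splits it as $\cA_0\oplus\cO$. We normalize Atiyah classes (see \cite{BF}) so that, on a smooth projective variety, the trace of the exponential is the Chern character. The Atiyah class of $\EE$ has one component along $X$ and one along $M$. Let $b$ be the first, and let $a$ be the traceless part of the second:
$$b\in H^0(X\times M,\cA\otimes\Omega_X[1])\ ,\qquad a\in H^0(X\times M,\cA_0\otimes G)\ .$$
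We regard both as elements of degree zero in the algebra
\begin{equation}\label{eq:algebra}
H^*(X\times M,\ \cA\otimes\cS_X\otimes\cS)\ .
\end{equation}
Any perfect complex $F$ on $X\times M$ has a similar class $b_F:F\to F\otimes\Omega_X[1]$. It is natural in $F$ and commutes with tensoring by complexes from $M$. Naturality applied to $a:\EE\to\EE\otimes G$ gives $ab=ba$.

\begin{lemma}\label{lem:taut}
The element $a\in H^0(M,R\pi_*\cA_0\otimes G)$ defines an isomorphism $(R\pi_*\cA_0)^\vee\to G$.
\end{lemma}

\pf By \cite[Theorem 4.1]{HT}, the map $(R\pi_*\cA_0)^\vee[-1]\to\Omega_M$ is an obstruction theory. In particular it is an isomorphism on cohomology sheaves in degree zero. Stable sheaves are simple, so the source is locally a complex of vector bundles in degrees $-1$ and $0$. Its cohomology in degree $-1$ is a subsheaf of a vector bundle, and vanishes at a general point by Theorem \ref{thm:moduli}. It is therefore zero.
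\qed

We use this to identify $G^\vee$ with $R\pi_*\cA_0$, so that $a$ becomes the canonical element of $G^\vee\otimes G$. One should think of $B$ as the polynomial functions on a space of traceless matrices, and of $a$ as the matrix variable. Table 1 records the analogy.

\begin{table}[t]
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|}
\hline\hline
Matrix integral & Moduli space\\
\hline\hline
space of traceless matrices & $G^\vee=R\pi_*\cA_0$\\ \hline
matrix variable & Atiyah class $a$\\ \hline
polynomial functions & $B=H^*(M,\cS)$\\ \hline
polynomial vector fields & $H^*(X\times M,\cA_0\otimes\cS)$\\ \hline
integration by parts & Lemma \ref{lem:parts}\\ \hline
trace of a Jacobian & Riemann-Roch (Lemma \ref{lem:RR})\\
\hline\hline
\end{tabular}
\caption{Dictionary between matrix integrals and integrals over $M$}
\end{center}
\end{table}

Let $\partial:\cS\to\cS\otimes G$ be the derivation which is the identity on $G$.

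\begin{definition}
A vector field is an element
$$\xi\in H^*(M,\cS\otimes G^\vee)=H^*(X\times M,\cA_0\otimes\cS)\ .$$
Its Jacobian $\partial\xi$ is an endomorphism of $G^\vee$ with coefficients in $\cS$. Its divergence $\dv\xi\in B$ is the trace of $\partial\xi$.
\end{definition}

Suppose that $\xi$ has even degree. Composing $\partial$ with contraction against $\xi$ gives a derivation of $\cS$. This induces derivations $z\mapsto\xi(z)$ of $B$ and of the algebra (\ref{eq:algebra}), which commute with the trace and with integration over $X$. Directly from the definitions,
\begin{equation}\label{eq:leibniz}
\xi(a)=\xi\ ,\qquad \xi(b)=0\ ,\qquad \dv(z\xi)=z\dv\xi+\xi(z)\quad(z\in B)\ .
\end{equation}

\subsection{Integration by Parts}

Fix a projective resolution of singularities $f:Y\to M$. Pulling back forms gives a ring homomorphism $f^*:B\to\bigoplus H^q(Y,\Omega_Y^p)=H^*(Y,\CC)$. For $z\in B$ we write $\int z=\int_Yf^*z$.

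\begin{lemma}\label{lem:parts}
Every vector field $\xi$ satisfies $\int\dv\xi=0$.
\end{lemma}

\pf Let $\omega_M$ be the dualizing line bundle of $M$. The integral sees only the component of $B$ in $H^0(M,\Sym^dG)$. On this component it is induced by
$$\Sym^dG\longrightarrow Rf_*\omega_Y[d]\longrightarrow\omega_M[d]\ ,$$
followed by the trace map $H^d(M,\omega_M)\to\CC$. It thus suffices to show that the composite
$$\Sym^{d+1}G\otimes G^\vee\stackrel{\dv}{\longrightarrow}\Sym^dG\longrightarrow\omega_M[d]$$
is zero in the derived category. By adjunction this is the same as a morphism
$$(\Sym^{d+1}G)[-d-1]\longrightarrow\omega_M\otimes\Omega_M\ .$$
The source lies in degrees $\le0$ and the target is a sheaf. The morphism is therefore determined by its effect on the cohomology sheaf in degree zero. That sheaf vanishes on the smooth locus of $M$, where it is $\Omega_M^{d+1}$. Since the target is torsion free, the morphism is zero.
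\qed

\subsection{The Equations}

For $j\ge0$ and $\gamma\in H^*(X,\CC)$ define
$$p_j=\tr\big((a+b)^j\big)\in H^*(X,\CC)\otimes B\ ,\qquad p_j(\gamma)=\int_X\gamma\,p_j\in B\ .$$
The scalar that we removed from the Atiyah class in defining $a$ is $c_1(N)/r$. Hence $p_j$ pulls back to the rational class $j!\,\ch_j(\EE\otimes N^{-1/r})$ on $X\times Y$, and
\begin{equation}\label{eq:real}
\overline{f^*p_j(\gamma)}=f^*p_j(\overline{\gamma})\ .
\end{equation}
We give names to some of these classes:
\begin{equation}\label{eq:PSR}
P_j=p_j(\mathrm{pt})\ ,\qquad S_j=p_j(\sigma)\ ,\qquad
R_j=\frac{p_{j+2}(\bs)}{(j+1)(j+2)}=\frac12\int_X\bs\,\tr(b^2a^j)\ .
\end{equation}
Thus $P_0=r$ and $P_1=0$. We also set
\begin{equation}\label{eq:stau}
s=\frac{P_2}{2r}\ ,\qquad h=-p_2(H)\ ,\qquad \tau=\frac{S_2}{2}\ ,\qquad \bt=R_0\ .
\end{equation}
By (\ref{eq:real}), $\tau$ and $\bt$ become complex conjugates on $Y$. Since $\tau=\frac12\int_X\sigma\tr(a^2)$, the class $f^*\tau$ is a holomorphic two-form which, at a general point, is a non-zero constant multiple of (\ref{eq:mukai}).

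\begin{definition}
Let $\cI\subset B$ be the subalgebra generated by the classes $p_j(\gamma)$ with $\gamma\in H^{1,1}(X)\oplus H^3(X,\CC)\oplus H^4(X,\CC)$.
\end{definition}

Notice that $\cI$ contains $h$ and all the $P_j$, and that $f^*\cI$ is preserved by complex conjugation.

The vector fields that we use are
\begin{equation}
\xi_k=\bs\,\Big(a^k-\frac1r\tr(a^k)\Big)\ ,\qquad k\ge1\ .
\end{equation}
They have degree two. By (\ref{eq:leibniz}) and the cyclic invariance of the trace,
$$\xi_k\big(p_j(\gamma)\big)=j\int_X\gamma\,\tr\big((a+b)^{j-1}\xi_k\big)\ .$$
This vanishes if $\gamma\bs=0$, while $\sigma\bs$ is the class of a point. We conclude that
\begin{equation}\label{eq:action}
\xi_k(\cI)=0\ ,\qquad \xi_k(\bt)=0\ ,\qquad
\xi_k(S_j)=j\Big(P_{j+k-1}-\frac1rP_{j-1}P_k\Big)\ .
\end{equation}

To compute the divergences we need the Riemann-Roch theorem for endomorphisms (cf.\ \cite{Ca}, \cite{Ma}), with parameters. We include a proof of the case required. Here $\Tr$ is the trace of an endomorphism of a perfect complex on $M$.

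\begin{lemma}\label{lem:RR}
Let $F$ and $W$ be perfect complexes on $X\times M$ and $M$ respectively, and let $\varphi:F\to F\otimes W$ be a morphism. Then
$$\Tr\big(R\pi_*(\bs\varphi)\big)=\frac12\int_X\bs\,\tr(b_F^2\,\varphi)\quad\text{in }H^2(M,W)\ .$$
\end{lemma}

\pf Let $\eta_F$ be the composite
$$F\longrightarrow\pi^*R\pi_*F\otimes K[2]\longrightarrow F\otimes K[2]$$
of the unit of Grothendieck duality with the evaluation map. Duality identifies the endomorphism complex of $R\pi_*F$ with $R\pi_*R\mathcal{H}om(F,\pi^*R\pi_*F\otimes K[2])$. Under this identification, the first arrow induces the operation $\psi\mapsto R\pi_*\psi$. The second arrow, followed by $\int_X\tr$, induces $\Tr$. Hence
\begin{equation}\label{eq:eta}
\Tr(R\pi_*\psi)=\int_X\tr(\eta_F\,\psi)
\end{equation}
for any endomorphism $\psi$ of $F$ with coefficients in a perfect complex from $M$.

The transformation $\eta$ is induced by a morphism of kernels $\delta_*\cO_X\to\delta_*K[2]$ on $X\times X$, where $\delta$ is the diagonal embedding. This morphism does not depend on $M$. The Hochschild-Kostant-Rosenberg isomorphism $\delta^*\delta_*\cO_X\cong\cS_X$ is given by the powers of the universal Atiyah class \cite[\S4]{Ca}. It follows that there are fixed classes $t_i\in H^i(X,\Omega_X^i)$ with
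$$\eta_F=t_0\,b_F^2+t_1\,b_F+t_2\ .$$
Apply (\ref{eq:eta}) with a point in place of $M$, with $F=\cO_X(nH)$ and with $\psi$ the identity. The leading term in $n$ shows that $t_0=\frac12$. Since $\bs t_1=\bs t_2=0$, the lemma follows on taking $\psi=\bs\varphi$.
\qed

\begin{prop}\label{prop:div}
We have $\dv\xi_1=2r\bt$, and for all $k\ge1$
\begin{equation}\label{eq:div}
\dv\xi_k-2\sum_{i+j=k-1}R_iP_j\ \in\ \cI\ .
\end{equation}
\end{prop}

\pf Let $\varphi:\cA\to\cA\otimes\Sym^{k-1}G$ be the map $v\mapsto\sum_{i+j=k-1}a^iva^j$. Since $a$ is the canonical element and $\partial$ is a derivation, the Jacobian of $\xi_k$ is the block of $R\pi_*(\bs\varphi)$ which maps $R\pi_*\cA_0$ to itself. The other diagonal block belongs to the summand $\cO$ of $\cA$. It has trace zero by Lemma \ref{lem:RR}, because $b_{\cO}=0$. We may thus apply Lemma \ref{lem:RR} with $F=\cA$.

Now $b_{\cA}$ is the commutator with $b$, and the trace of $v\mapsto uvu'$ on $\cA$ is $\tr(u)\tr(u')$. Therefore
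$$\dv\xi_k=\frac12\sum_{i+j=k-1}\int_X\bs\,\Big(\tr(b^2a^i)\tr(a^j)-2\tr(ba^i)\tr(ba^j)+\tr(a^i)\tr(b^2a^j)\Big)\ .$$
Multiplication by $\bs$ kills $H^q(X,\Omega_X^p)$ for $q>0$. In particular $\bs\tr(a^j)=\bs P_j$, so the outer terms contribute $2\sum R_iP_j$.

For the same reason, the middle term involves only the K\"unneth components of $\tr(ba^i)$ and $\tr(ba^j)$ in $H^0(\Omega^1_X)\otimes B$. Up to constants these are the corresponding components of $p_{i+1}$ and $p_{j+1}$. Their coefficients have the form $p_{i+1}(\gamma)$ and $p_{j+1}(\gamma)$ with $\gamma\in H^3(X,\CC)$, so the middle term lies in $\cI$. If $k=1$ it vanishes, since $\tr(b)=c_1(L)$ lies in $H^1(\Omega^1_X)$.
\qed

\begin{prop}[Loop equations]\label{prop:loop}
For all $z\in\cI$, $k\ge1$, $j\ge2$ and $m\ge0$,
\begin{align}
\int z\,\dv\xi_k&=0\ ,\label{eq:loop0}\\
\int z\,S_j\,\dv\xi_k&=-j\int z\,\Big(P_{j+k-1}-\frac1rP_{j-1}P_k\Big)\ ,\label{eq:loop1}\\
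\int z\,(\tau\bt)^m&=m!\int z\,(-s)^m\ .\label{eq:loop2}
\end{align}
\end{prop}

\pf For the first two, apply Lemma \ref{lem:parts} to $z\xi_k$ and $zS_j\xi_k$, and use (\ref{eq:leibniz}) and (\ref{eq:action}). For the third, apply it to $z\tau^m\bt^{\,m-1}\xi_1$. As $\xi_1(\tau)=2rs$ and $\dv\xi_1=2r\bt$, we get
$$\int z\,(\tau\bt)^m=-m\int zs\,(\tau\bt)^{m-1}\ .$$
Since $zs\in\cI$, the result follows by induction on $m$.
\qed

\section{Solution of the Equations}\label{sec:solve}

From now on we work in $H^*(Y,\CC)$, and use the same letters for elements of $B$ and their images. For $u,u'\in\cI$ we write $u\equiv u'$ if $\int zu=\int zu'$ for all $z\in\cI$. This is congruence modulo an ideal of $\cI$, and we extend it coefficientwise to power series in a variable $t$.

For $x\in X$ let $\EE_x$ be the derived pull-back of $\EE$ to $\{x\}\times Y$. Let $w_j\in H^{2j}(Y,\mathbb{Q})$ be the $j$-th Chern class of the formal twist $\EE_x\otimes N^{-1/r}$. It does not depend on $x$. If $w(t)=\sum w_jt^j$ and $P(t)=\sum P_jt^j$, then Newton's identities read
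\begin{equation}\label{eq:newton}
t\,\frac{w'(t)}{w(t)}=r-P(-t)\ .
\end{equation}
In particular $w_j\in\cI$.

\begin{thm}\label{thm:solve}
We have
\begin{equation}\label{eq:solution}
P(t)\equiv\frac{r}{\sqrt{1-4st^2}}\ ,\qquad
w(t)\equiv\Big(\frac{1+\sqrt{1-4st^2}}{2}\Big)^{r}\ .
\end{equation}
In particular $w_{2r}\equiv-s^r$.
\end{thm}

\pf The series $P(t)$ is invertible in $\cI[[t]]$. Put $y=r/P(t)$, and define classes $T_i$ by
$$\sum_{i\ge0}T_it^i=\frac{1}{2P(t)}\sum_{k\ge1}(\dv\xi_k)\,t^{k-1}\ .$$
By Proposition \ref{prop:div}, $T_0=\bt$ and $T_i-R_i\in\cI$. Taking conjugates and using (\ref{eq:real}) and (\ref{eq:PSR}) gives
\begin{equation}\label{eq:Tbar}
\overline{T}_i-\frac{S_{i+2}}{(i+1)(i+2)}\in\cI\ .
\end{equation}
Let $z\in\cI$. Equation (\ref{eq:loop0}) gives $\int zT_i=0$, and (\ref{eq:loop1}) gives
\begin{equation}\label{eq:ST}
\sum_{i\ge0}t^i\int z\,S_jT_i=-\frac j2\int\frac{z}{P(t)}\sum_{k\ge1}\Big(P_{j+k-1}-\frac1rP_{j-1}P_k\Big)t^{k-1}\ .
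\end{equation}

We now compute $\int z\,\tau\,T_i$ in two ways. First, (\ref{eq:ST}) with $j=2$ says that
\begin{equation}\label{eq:way1}
\sum_{i\ge0}t^i\int z\,\tau\,T_i=-\int z\,\frac{1-y}{2t^2}\ .
\end{equation}
Second, since $T_0$ pairs to zero with $\cI$, (\ref{eq:Tbar}) and the constant term of (\ref{eq:ST}) give
$$\int z\,\bt\,\overline{T}_i=\frac{1}{(i+1)(i+2)}\int z\,S_{i+2}T_0=-\int z\,\frac{P_{i+2}}{2r(i+1)}\ .$$
The $P_j$ are real. Replacing $z$ by $\overline z$ and conjugating, we obtain
\begin{equation}\label{eq:way2}
\int z\,\tau\,T_i=-\int z\,\frac{P_{i+2}}{2r(i+1)}\ .
\end{equation}
Comparison of (\ref{eq:way1}) with (\ref{eq:way2}) shows that
$$1-y\equiv\sum_{j\ge2}\frac{P_j\,t^j}{r(j-1)}\ .$$

Apply the operator $t\frac{d}{dt}-1$ to both sides. The right hand side becomes $y^{-1}-1$, so
\begin{equation}\label{eq:ode}
y-ty'\equiv y^{-1}\ ,\qquad\text{i.e.}\qquad y^2-\frac t2\,(y^2)'\equiv1\ .
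\end{equation}
Thus only the coefficients of $1$ and $t^2$ in $y^2$ can be non-zero modulo $\equiv$. Since $y=1-2st^2+\cdots$, we get $y^2\equiv1-4st^2$. This is the first formula.

By (\ref{eq:ode}), the operator $t\frac{d}{dt}\log$ takes $\big((1+y)/2\big)^r$ to $r-ry^{-1}$. Together with (\ref{eq:newton}) this proves the second formula. Finally, let $y_0=\sqrt{1-4st^2}$. Then
$$\Big(\frac{1+y_0}{2}\Big)^r+\Big(\frac{1-y_0}{2}\Big)^r$$
is a polynomial in $t$ of degree at most $r$, and its second summand begins with $s^rt^{2r}$. The coefficient of $t^{2r}$ in the first summand is therefore $-s^r$.
\qed

\remark A vector bundle of rank $r$ has no Chern class in degree $2r$. The relation $w_{2r}\equiv-s^r$ thus moves the class $s^r$ onto the sheaves which are singular at $x$. Its degree $2r$ is exactly the amount by which $\vd$ drops when $c_2$ is lowered by one. This is why nothing is lost in the argument of the next section.

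\section{The Existence Theorem}\label{sec:existence}

We can now prove the following results. In all of them the ample divisor $H$, the rank $r\ge2$ and the line bundle $L$ are arbitrary.

\begin{thm}\label{thm:general}
Let $X$ be a smooth projective surface with a non-zero holomorphic two-form $\sigma$, and let $\kappa$ be as in Definition \ref{def:kappa}. If $\vd(r,L,c)\ge\kappa-1$, then there is a semistable sheaf of type $(r,L,c)$.
\end{thm}

\begin{thm}[Converse to the Bogomolov inequality]\label{thm:main}
Let $X$ be a smooth projective surface. Suppose that $|K|$ contains a smooth connected curve of genus at least two, or that $K$ is trivial. If the integer $c$ satisfies
$$2rc-(r-1)L^2\ \ge\ (r^2-1)\chi(\cO_X)\ ,$$
then there is a semistable torsion free sheaf on $X$ of rank $r$, with determinant $L$ and $c_2=c$. If $r$ and $L\cdot H$ are coprime, this sheaf is stable.
\end{thm}

\begin{cor}\label{cor:HE}
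Let $X$ be as in Theorem \ref{thm:main}, with a K\"ahler form in the class of $H$. Then there is a holomorphic vector bundle $E$, of rank $r$ and determinant $L$, which admits a Hermitian-Einstein metric and satisfies
$$0\ \le\ \Delta(E)\ <\ (r^2-1)\chi(\cO_X)+2r\ .$$
\end{cor}

\subsection{The Coprime Case}

\noindent{\em Proof of Theorem \ref{thm:general} when $r$ and $L\cdot H$ are coprime.}
Let $d_0=\vd(r,L,c)$. Choose $j$ so large that Theorem \ref{thm:moduli} and Lemma \ref{lem:rank} apply to the moduli space $M$ of sheaves of type $(r,L,c+j)$. Its dimension is $d=d_0+2rj$. Let $2m$ be the rank of $\tau$ at a general point. Then
$$d-2m\le\kappa\le d_0+1\ .$$
As $d-2m$ and $d_0$ have the same parity, $d-2m\le d_0$. In other words $m\ge rj$.

By Part 3 of Theorem \ref{thm:moduli}, the class $h$ is represented on $Y$ by a semipositive $(1,1)$-form which is positive at a general point. The form $\tau^m$ is holomorphic and not identically zero. Hence $\int(\tau\bt)^mh^{d-2m}\ne0$. By (\ref{eq:loop2}) and Theorem \ref{thm:solve},
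\begin{equation}\label{eq:key}
\int w_{2r}^{\,j}\ s^{m-rj}\,h^{d-2m}=\pm\int s^mh^{d-2m}=\pm\frac1{m!}\int(\tau\bt)^mh^{d-2m}\ne0\ .
\end{equation}
In particular $w_{2r}^{\,j}\ne0$.

Now pick distinct points $x_1,\dots,x_j$ in $X$. Let $U_i\subset Y$ be the open set corresponding to sheaves which are locally free at $x_i$. Over $U_i$ the complex $\EE_{x_i}$ is a vector bundle of rank $r$, so $w_{2r}$ vanishes on $U_i$ and lifts to $H^{4r}(Y,U_i)$. It follows that $w_{2r}^{\,j}$ lifts to $H^{4rj}(Y,U_1\cup\dots\cup U_j)$. By (\ref{eq:key}) the sets $U_i$ cannot cover $Y$.

There is thus a stable sheaf $E$ of type $(r,L,c+j)$ which fails to be locally free at each of the $j$ points. Then $E^{\vee\vee}$ is stable and has $c_2\le c$. By the Remark in Section \ref{sec:stability} this is enough.
\qed

\subsection{The General Case}

We reduce to the coprime case by blowing up a point, a device familiar from Donaldson theory.
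\medskip

\noindent{\em Proof of Theorem \ref{thm:general}.}
Let $\beta:\widehat X\to X$ be the blow-up of a point not on $C$, with exceptional curve $e$. Set $\widehat L=L+e$ and $H_t=H-te$. Let $n$ be a large multiple of $r$. Then $\widehat H=nH_{1/n}$ is ample, and $\widehat L\cdot\widehat H=nL\cdot H+1$ is prime to $r$.

The divisor of $\beta^*\sigma$ is the disjoint union of $C$ and $e$. Both $\widehat L$ and $K_{\widehat X}$ have degree $-1$ on $e$. The bundle $V=\cO_e^{\,r-1}\oplus\cO_e(-1)$ has $h^0(\End_0V\otimes\cO_e(-1))=r-1$. Therefore
$$\kappa(\widehat X,\beta^*\sigma,r,\widehat L)\le\kappa+r-1\ ,\qquad
\vd(r,\widehat L,c)=\vd(r,L,c)+r-1\ .$$
By the coprime case there is an $\widehat H$-stable sheaf $F$ of type $(r,\widehat L,c)$ on $\widehat X$. Its discriminant does not depend on $n$, so we may assume that $2n^2>r^2\Delta(F)$.

We claim that $F$ is semistable with respect to $\beta^*H$. If not, it is unstable for $H_t$ when $t>0$ is small. By \cite[\S4.C]{HL} there are then $0<t<1/n$ and a subsheaf $F'$ of rank $0<r'<r$ such that the class $\zeta=rc_1(F')-r'c_1(F)$ satisfies
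$$\zeta\cdot H_t=0\ ,\qquad \zeta^2\ge-\frac{r^2}{4}\Delta(F)\ .$$
Write $\zeta=\beta^*\zeta_0+ke$. Then $k$ is congruent to $-r'$ modulo $r$, so $k\ne0$. Hence $\zeta_0\cdot H=-tk$ is a non-zero integer, and $|k|>n$. The Hodge index theorem now gives
$$\zeta^2\le\frac{t^2k^2}{H^2}-k^2<-\frac{n^2}{2}\ .$$
This contradicts the choice of $n$, and proves the claim.

It follows that $E=(\beta_*F)^{\vee\vee}$ is a semistable bundle on $X$ with determinant $L$. The sheaves $R^1\beta_*F$ and $E/\beta_*F$ have finite length, so $\chi(F)\le\chi(E)$. Since $\widehat L\cdot(\widehat L-K_{\widehat X})=L\cdot(L-K)$, Riemann-Roch turns this into $c_2(E)\le c$.
\qed

\noindent{\em Proof of Theorem \ref{thm:main}.}
If $K$ is trivial then $\kappa=0$. Otherwise choose $\sigma$ so that $C$ is the given curve. By adjunction $K|_C$ is a theta characteristic, so $\kappa\le1$ by Theorem \ref{thm:theta} in the Appendix. In both cases Theorem \ref{thm:general} applies whenever $\vd\ge0$.
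\qed

\noindent{\em Proof of Corollary \ref{cor:HE}.}
Apply Theorem \ref{thm:main} with the value of $c$ for which $0\le\vd<2r$. Let $E$ be the direct sum of the double duals of the Jordan-H\"older factors of the resulting sheaf. Then $E$ is a polystable bundle with determinant $L$ and $c_2(E)\le c$. It has a Hermitian-Einstein metric by \cite{Do}, \cite{UY}. The lower bound is the Bogomolov inequality.
\qed

\remarks
\begin{enumerate}
\item If $K$ is trivial, a stable sheaf has $\Ext^2(E,E)_0=0$ and hence $\vd\ge0$. For coprime rank and degree the bound in Theorem \ref{thm:main} is then necessary as well as sufficient, and we recover a known result \cite{Y} by a different method. On a surface of general type there can also be stable bundles with $\vd<0$, such as the tangent bundle of a ball quotient. We say nothing about these.
\item Some hypothesis on $X$ is needed. On $\mathbb{P}^2$ the type $(5,\cO(-1),3)$ has $\vd=2$. A semistable sheaf of this type would have $H^0=H^2=0$ and $\chi=1$, which is impossible.
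\item The smoothness of $C$ is used only in the Appendix. We do not know whether $\kappa\le1$ for every canonical divisor on a minimal surface of general type. If so, Theorem \ref{thm:general} would extend Theorem \ref{thm:main} to all such surfaces with $p_g>0$.
\end{enumerate}

\appendix
\section{Higgs Fields with Values in a Theta Characteristic}\label{sec:appendix}

In this Appendix $C$ is any smooth connected projective curve of genus $g\ge2$, and $\theta$ is a line bundle with $\theta^2\cong K_C$. The rank two case of the following statement is closely related to the study of Mukai's form in \cite{OG1}.

\begin{thm}\label{thm:theta}
For every rank $r\ge 2$ and every determinant there is a vector bundle $V$ on $C$ with $h^0(\End_0V\otimes\theta)\le1$.
\end{thm}

\subsection{The General Higgs Bundle}

Twisting by a line bundle does not change $\End_0V$, so we need only fix the degree. Take a family of bundles of the given rank and degree, over a smooth irreducible variety $U$, whose Kodaira-Spencer maps are onto. After shrinking $U$, the number
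$$n=h^0(\End V\otimes\theta)=h^1(\End V\otimes\theta)$$
is constant. The pairs $(V,\Phi)$ with $\Phi\in H^0(\End V\otimes\theta)$ then form a vector bundle $Z\to U$, whose formation commutes with base change. We must show that $n\le h^0(\theta)+1$.

For $(V,\Phi)\in Z$ define sheaves $\fz$ and $Q$ by the exact sequence
\begin{equation}\label{eq:zQ}
0\longrightarrow\fz\longrightarrow\End V\stackrel{\ad\Phi}{\longrightarrow}\End V\otimes\theta\longrightarrow Q\longrightarrow0\ .
\end{equation}
A tangent vector to $Z$ determines a section of $Q$. It is the class of the derivative $\dot\Phi$, computed in any local trivialization of the family.

\begin{lemma}\label{lem:Q}
Every section of $Q$ arises in this way, and $h^1(Q)=n$.
\end{lemma}

\pf Let $\mathbb{H}^i$ be the hypercohomology of the two middle terms of (\ref{eq:zQ}). First order deformations of the pair are classified by $\mathbb{H}^1$ (see \cite{BR}), and by our choice of $U$ all of them come from tangent vectors to $Z$. The map $\mathbb{H}^1\to H^0(Q)$ is onto because $H^2(\fz)=0$. This proves the first statement.

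Since $Z\to U$ is smooth, $\mathbb{H}^1\to H^1(\End V)$ is onto. The long exact sequence then gives $H^1(\End V\otimes\theta)\cong\mathbb{H}^2\cong H^1(Q)$.
\qed

By the Jordan type of a matrix we mean the unordered list of the partitions attached to its distinct eigenvalues. Let $\fg=\mathfrak{gl}_r$. For $A\in\fg$, let $\fc(A)$ be the span of the projections $\varpi_i$ onto the generalized eigenspaces of $A$. If $A(t)$ is a holomorphic arc through $A$ of constant Jordan type, with distinct eigenvalues $\lambda_i(t)$, then
\begin{equation}\label{eq:arc}
\dot A\ \in\ \sum_i\dot\lambda_i\varpi_i+[\fg,A]\ .
\end{equation}
Indeed, the matrices $A(t)-\sum_i(\lambda_i(t)-\lambda_i(0))\varpi_i(t)$ are all conjugate to $A$ for small $t$.

Divide $Z\times C$ into finitely many smooth irreducible locally closed strata, on each of which the Jordan type of $\Phi(y)$ is constant. By generic smoothness, over a dense open subset of $Z$ every stratum is smooth over $Z$, and the open stratum meets every fibre. From now on $(V,\Phi)$ lies in this subset.

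\begin{lemma}\label{lem:free}
The sheaf $Q$ is locally free.
\end{lemma}

\pf Fix $y\in C$, trivialize $V$ and $\theta$ near $y$, and put $A=\Phi(y)$. Any tangent vector to $Z$ lifts to the stratum through $((V,\Phi),y)$. So by (\ref{eq:arc}),
\begin{equation}\label{eq:constraint}
\dot\Phi(y)\in[\fg,A]+\fc(A)+\CC\,\Phi'(y)\ ,
\end{equation}
where $\Phi'$ is the derivative along $C$.

The sheaf $\fz$ is a subbundle of $\End V$. Its orthogonal $\fz^\perp$ for the trace form is, locally, the saturation of the image of $\ad\Phi$. A germ of a section of $\fz^\perp$ at $y$ thus gives a torsion element of $Q$, which extends by zero to a global section. By Lemma \ref{lem:Q} and (\ref{eq:constraint}), the fibre of $\fz^\perp$ at $y$ satisfies
$$[\fg,A]\ \subset\ \fz_y^\perp\ \subset\ [\fg,A]+\fc(A)+\CC\,\Phi'(y)\ .$$
The projections $\varpi_i$ extend to local holomorphic endomorphisms commuting with $\Phi$, so $\fc(A)\subset\fz_y$. The trace form is non-degenerate on $\fc(A)$, and hence $\fc(A)\cap\fz_y^\perp=0$. It follows that $[\fg,A]$ has codimension at most one in $\fz_y^\perp$.

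But both spaces have even dimension. Their dimensions are those of the conjugacy classes of $A$ and of a general value of $\Phi$. They are therefore equal, and $\ad\Phi$ has constant rank.
\qed

\subsection{The Dimension Count}

\noindent{\em Proof of Theorem \ref{thm:theta}.}
Let $\rho$ be the rank of $\ad\Phi$. By Lemma \ref{lem:free} the trace form gives $Q\cong\fz^\vee\otimes\theta$. Taking degrees in (\ref{eq:zQ}), we find that $-2\deg\fz=\rho(g-1)$. As $\deg\theta=g-1$, we have $\chi(Q)=-\deg\fz$. Lemma \ref{lem:Q} then gives
\begin{equation}\label{eq:h0Q}
h^0(Q)=n+\frac{\rho}{2}(g-1)\ .
\end{equation}

Let $k$ be the number of distinct eigenvalues on the open stratum. The elementary symmetric functions of these $k$ eigenvalues are locally bounded on $C$, so they extend to holomorphic sections. This defines, near $(V,\Phi)$, a holomorphic map
$$Z\longrightarrow\bigoplus_{j=1}^kH^0(\theta^j)\ .$$
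Suppose that a tangent vector is killed by the differential of this map. At a general $y\in C$ all the $\dot\lambda_i$ vanish, so $\dot\Phi(y)\in[\fg,\Phi(y)]$ by (\ref{eq:arc}). The corresponding section of $Q$ vanishes generically, and is zero by Lemma \ref{lem:free}. By Lemma \ref{lem:Q} it follows that
\begin{equation}\label{eq:bound}
h^0(Q)\ \le\ \sum_{j=1}^kh^0(\theta^j)\ \le\ h^0(\theta)+1+\frac{k(k-1)}{2}(g-1)\ .
\end{equation}
Here we used $h^0(\theta^2)=g$, and $h^0(\theta^j)=(j-1)(g-1)$ for $j\ge3$.

The conjugacy class of a matrix with $k$ distinct eigenvalues has dimension at least $k(k-1)$, so $\rho\ge k(k-1)$. Comparing (\ref{eq:h0Q}) with (\ref{eq:bound}) gives $n\le h^0(\theta)+1$, as required.
\qed

\end{document}
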